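\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ee}{\mathrm{e}}

\begin{document}

\title[Differentiability of the Quenched Rate Function]{Differentiability of the Quenched Rate Function for Random Walk in a Random Environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A nearest-neighbor random walk in a uniformly elliptic i.i.d.\ environment on $\ZZ^d$ satisfies a quenched large deviation principle, by theorems of Zerner and Varadhan. For $d\geq2$, smoothness of the rate function $I_q$ has so far been obtained only where $I_q$ equals the averaged rate function. We prove that $I_q$ is continuously differentiable at every interior velocity $\xi$ such that $I_q$ is not affine on $[0,\xi]$. Dually, the quenched logarithmic moment generating function is strictly convex above its minimum. This holds for every such environment when $d=2$. When $d\geq3$, it holds if the transition probabilities at a site are smooth functions of finitely many Gaussian or uniform variables. The disorder may be arbitrarily strong, and no transience is assumed.
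\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model}

Fix $d\geq2$. Write $|\cdot|$ for the $\ell^1$ norm, $[y]$ for a lattice point nearest to $y\in\RR^d$, and $U:=\{z\in\ZZ^d:|z|=1\}$. An environment $\omega$ attaches to each site $x$ a probability vector $\omega_x=(\pi(x,x+z))_{z\in U}$. It determines a Markov chain $(X_n)_{n\geq0}$ started at the origin, whose law $P_o^\omega$ is called quenched. Drawing $\omega$ from a measure $\PP$ gives a random walk in a random environment (RWRE), and integrating $P_o^\omega$ against $\PP$ gives the averaged law. Our standing assumption is that
\begin{equation}\label{standing}
\mbox{$(\omega_x)_{x\in\ZZ^d}$ is i.i.d., and $\min_{z\in U}\pi(0,z)$ is a.s.\ at least a positive constant.}
\end{equation}
The walk is non-nestling if the local drift $\sum_z\pi(0,z)z$ has, in some fixed direction, a projection which is positive and bounded away from zero. It then has a limiting velocity $\xi_o\neq0$.

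\subsection{Survey of results on quenched large deviations}

The quenched large deviation principle (LDP) for $X_n/n$ is due to Greven and den Hollander \cite{GdH} on $\ZZ$, and to Zerner \cite{Zerner} for nestling walks on $\ZZ^d$. The general statement is Varadhan's \cite{Varadhan}; see also \cite[Section 2]{DRSZ}.

\begin{theorem}[Quenched LDP]\label{LDP}
Under (\ref{standing}), for $\PP$-a.e.\ $\omega$ the laws of $X_n/n$ under $P_o^\omega$ satisfy the LDP with a deterministic convex rate function $I_q$, finite exactly on $\{|\xi|\leq1\}$. Moreover,
\begin{equation}\label{lambdastar}
-I_q(0)=\lambda_*:=\min_{\theta\in\RR^d}\ \operatorname*{ess\,sup}\ \log\sum_{z\in U}\pi(0,z)\ee^{\theta\cdot z}.
\end{equation}
\end{theorem}

It follows that $\Lambda_q(\theta):=\lim_n n^{-1}\log E_o^\omega[\ee^{\theta\cdot X_n}]$ exists, is the convex conjugate of $I_q$, and has minimum $\lambda_*$. Rosenbluth \cite{Rosenbluth} found a variational formula for $I_q$, but its minimizers are not known in general.

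\subsection{Previous results on regularity}

On $\ZZ$, the function $I_q$ can be computed from passage times. It is differentiable at nonzero interior velocities, and it may be affine on segments issuing from the origin \cite{GdH,CGZ,YilmazQuenched}.

In higher dimensions, regularity has been studied through the averaged rate function $I_a$. Under Sznitman's condition (\textbf{T}), Yilmaz \cite{YilmazAveraged} and Peterson and Zeitouni \cite{PZ} proved that $I_a$ is analytic and strictly convex on an open set whose closure contains the limiting velocity. They use the independence of regeneration blocks, which has no quenched counterpart.

Regularity passes to $I_q$ on open sets where $I_q=I_a$. For $d\geq4$, such sets exist near the limiting velocity under (\textbf{T}) \cite{YilmazEquality}, and at low disorder \cite{BMRS}. However, the two functions differ somewhere in every non-degenerate environment \cite{YilmazEquality}. For $d=2,3$ they can differ arbitrarily close to the limiting velocity \cite{YZ}. We know of no earlier differentiability result for $I_q$, with $d\geq2$, where the two differ.

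The problem is a relative of the differentiability of limit shapes. Bakhtin and Dow \cite{BD1,BD2} solved the latter for models in continuous space by shearing the environment, and Hassler \cite{Hassler} used shears in a lattice model. On $\ZZ^2$, differentiability was recently proved for first-passage percolation with Gamma weights \cite{OpenAI}, and then for directed last-passage percolation with general weights \cite{JRS}. Those two theorems are planar, and concern passage times which are monotone in scalar weights. In RWRE, favoring one step penalizes another, and there is no such monotonicity. Our proof does not use any of these results.

\subsection{Lyapunov norms}\label{norms}

Let $(w(x,\cdot))_{x\in\ZZ^d}$ be i.i.d.\ vectors indexed by $U$ such that
\begin{equation}\label{killed}
w(x,z)\geq\kappa\quad\mbox{and}\quad\sum_{z\in U}w(x,z)\leq\ee^{-2\nu}
\end{equation}
for some constants $\kappa,\nu>0$. The weight of a nearest-neighbor path is the product of the weights of its steps. For $D\subset\ZZ^d$, let $g_D(x,y)$ be the total weight of the paths from $x$ to $y$ whose vertices, except possibly the last one, lie in $D$. Put $g:=g_{\ZZ^d}$.

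Since $g_D(z,z)\leq(1-\ee^{-2\nu})^{-1}$, splitting a path at its first visit to $z$ gives
\begin{equation}\label{supermult}
g_D(x,z)g_D(z,y)\leq Cg_D(x,y).
\end{equation}
Hence the Lyapunov norm $\mu(y):=-\lim_n n^{-1}\EE\log g(0,[ny])$ exists. It is convex and positively homogeneous, and it satisfies $2\nu|y|\leq\mu(y)\leq C|y|$ and $\EE\log g(0,y)\leq C-\mu(y)$.

\begin{definition}
The law of $w$ is called smooth if $(\log w(0,z))_{z\in U}$ is distributed as $\varphi(Y)$, where $Y$ is a finite-dimensional standard Gaussian vector and $\varphi$ is a $C^2$ map with bounded second derivatives. The same definition applies to $\pi$.
\end{definition}

For example, an environment satisfying (\ref{standing}) is smooth if $\omega_0$ is a $C^2$ function of a point chosen uniformly from a closed cube of any dimension. Every uniformly elliptic single-site law is a weak limit of such laws.

\subsection{Our results}

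Most of the paper is devoted to

\begin{theorem}\label{norm}
Assume (\ref{killed}). If $d=2$, or if the law of $w$ is smooth, then $\mu$ is differentiable on $\RR^d\setminus\{0\}$.
\end{theorem}

Define the open sets
\[
\mathcal{C}:=\{\theta:\Lambda_q(\theta)>\lambda_*\},\qquad
\mathcal{A}:=\{\xi:|\xi|<1,\ I_q\mbox{ is not affine on }[0,\xi]\}.
\]
In Section \ref{ratesection}, we deduce our main result.

\begin{theorem}\label{main}
Assume (\ref{standing}). Suppose that $d=2$, or that the environment is smooth. Then $\Lambda_q$ is not affine on any non-degenerate segment in $\mathcal{C}$, and $I_q$ is continuously differentiable on $\mathcal{A}$.
\begin{itemize}
\item[(a)] $\mathcal{A}$ contains $\{1-c<|\xi|<1\}$ for some $c>0$.
\item[(b)] If the walk is non-nestling, then $\xi_o\in\mathcal{A}$.
\end{itemize}
\end{theorem}

\begin{remark}
We do not prove differentiability on the radial affine pieces of $I_q$, which correspond to $\nu=0$ in (\ref{killed}). Nor do we prove strict convexity of $I_q$, or treat non-smooth laws when $d\geq3$.
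\end{remark}

Theorem \ref{norm} is proved by contradiction. If $\mu$ has a corner, then sideways displacement has a linear price. This confines paths to a strip whose width is comparable to the deviations of $\log g$ from $-\mu$ (Section \ref{prelim}). After a tilt by an extreme subgradient, however, moving to one side is free to first order. A path can then pass through a succession of independent strips, and time its moves so as to collect rare favorable pieces of environment. It cannot beat $\mu$, so such pieces must be very rare (Section \ref{tails}). In Section \ref{diffsection}, we show that this is incompatible with the size of the deviations.

Several ingredients have precedents. Displacing slabs of the environment is a discrete form of the shears in \cite{BD1,Hassler}. The search for favorable pieces recalls the rare-stretch strategy for pinning models \cite{GT}. Bounding the non-random error of a subadditive quantity by its fluctuations goes back to Alexander \cite{Alexander}; see also \cite{Chatterjee,Tessera}. Splitting a geodesic by a topological theorem is an idea of Burago \cite{Burago}. Lemma \ref{gauss} is a semiconvex variant of the principle that upper deviations of a convex function of Gaussians control its lower deviations \cite{PV}.

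\section{Preliminary estimates}\label{prelim}

Assume (\ref{killed}). Unless stated otherwise, $C$ and $c$ denote positive constants which depend only on the law of $w$ and on the objects fixed in Section \ref{corner}. Averages over a family of paths are taken with probabilities proportional to the weights.

\subsection{Concentration and splitting}

\begin{lemma}\label{conc}
Suppose that some path counted in $g_D(x,y)$ has at most $n$ steps, where $n\geq1$. Then the paths with more than $Cn$ steps carry at most one eighth of $g_D(x,y)$, the mean number of visits to each site is at most $C$, and
\[
\PP\left(|\log g_D(x,y)-\EE\log g_D(x,y)|\geq s\right)\leq C\ee^{-cs^2/n}.
\]
\end{lemma}

\begin{proof}
Paths with more than $N$ steps weigh at most $C\ee^{-2\nu N}$ in total, while $g_D(x,y)\geq\kappa^n$. This proves the first claim, and bounds the mean length by $Cn$. The mean number $m_z$ of visits to $z$ is $g_D(x,z)g_D(z,y)/g_D(x,y)\leq C$. Thus $\sum_zm_z^2\leq Cn$.

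By Jensen's inequality, changing the weights on a set $S$ of sites lowers $\log g_D(x,y)$ by at most $C\sum_{z\in S}m_z$. The tail bound now follows from Talagrand's convex distance inequality \cite[Theorem 4.1.1]{Talagrand}, applied to finite sets increasing to $D$.
\end{proof}

\begin{lemma}\label{split}
Let $\Gamma$ be a family of paths from $0$ to $y$, each with at most $n$ steps ($n\geq2$), which carries at least half of $g_D(0,y)>0$. Let $g^\Gamma(z,z')$ be the total weight of the paths from $z$ to $z'$ that occur as subpaths of members of $\Gamma$. There exists $(z_0,\ldots,z_N)\in\Gamma$ such that, with $\Psi_i:=\log g_D(0,z_i)$, the following hold.
\begin{itemize}
\item[(a)] $\log g^\Gamma(z_i,z_j)\geq\Psi_j-\Psi_i-C\log n$ whenever $i\leq j$.
\item[(b)] For every $\alpha\in[0,1]$, there are $d+2$ pairs $i\leq j$ for which
\[
\sum(z_j-z_i)=\alpha y+O(1)\quad\mbox{and}\quad\sum(\Psi_j-\Psi_i)=\alpha\Psi_N+O(\log n).
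\]
\end{itemize}
\end{lemma}

\begin{proof}
By (\ref{supermult}), the members of $\Gamma$ which visit $z$ and then $z'$ weigh at most
\[
g_D(0,z)g^\Gamma(z,z')g_D(z',y)\leq Cg_D(0,y)\,\frac{g_D(0,z)g^\Gamma(z,z')}{g_D(0,z')}.
\]
There are at most $(2n+1)^{2d}$ relevant pairs $(z,z')$. Summing over those for which the last fraction is below $n^{-C}$ proves (a). It follows that $-C\leq\Psi_{i+1}-\Psi_i\leq C\log n$. Also, $0\leq\Psi_0\leq C$.

Stromquist and Woodall \cite{SW} proved that, given $k$ non-atomic probability measures on an interval and $\alpha\in[0,1]$, some union of at most $k$ subintervals has measure $\alpha$ under each of them. Interpolate $i\mapsto(z_i,\Psi_i)$ linearly. Apply the theorem to Lebesgue measure on $[0,N]$ and to the $d+1$ measures whose densities are the coordinates of the derivative plus a large constant, all normalized. Rounding the endpoints of the intervals gives (b).
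\end{proof}

\begin{lemma}\label{rate}
If $n\geq C$, $|y-x|\leq n$, and $D$ contains all sites within distance $n^{0.7}$ of the segment $[x,y]$, then $\EE\log g_D(x,y)\geq-\mu(y-x)-Cn^{0.7}$.
\end{lemma}

\begin{proof}
Put $\phi(y):=-\EE\log g(0,y)$, and let $y\neq0$. By Lemma \ref{conc}, with positive probability
\[
|\log g(z,z')+\phi(z'-z)|\leq C|y|^{0.51}\quad\mbox{for all }|z|,|z'|\leq C|y|.
\]
On this event, apply Lemma \ref{split} to the paths from $0$ to $2y$ with at most $C|y|$ steps, taking $\alpha=1/2$. By (\ref{supermult}), we get $\phi(y)\leq\frac12\phi(2y)+C|y|^{0.51}$. Iteration gives $\phi(y)\leq\mu(y)+C|y|^{0.51}$.

Now divide $[x,y]$ into at most $Cn^{0.31}$ pieces of length at most $n^{0.69}$. For each piece, keep only the paths with at most $Cn^{0.69}$ steps; these stay in $D$. The total error is at most $Cn^{0.31}n^{0.69\cdot0.51}\leq Cn^{0.7}$.
\end{proof}

\subsection{Bridges at a corner}\label{corner}

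From here until the end of Section \ref{diffsection}, suppose that $\mu$ is not differentiable at some $\xi\neq0$. Choose $v$ such that $\theta'\mapsto\theta'\cdot v$ is not constant on the subdifferential $\partial\mu(\xi)$. Write a maximizer as $\theta+\zeta$ and a minimizer as $\theta-\zeta$. Then $\zeta\cdot v>0$ and $\zeta\cdot\xi=0$. The function $\delta(y):=\mu(y)-\theta\cdot y$ satisfies
\begin{equation}\label{freejump}
\delta(\xi)=0,\qquad\delta(y)\geq|\zeta\cdot y|,\qquad\lim_{R\to\infty}\delta(R\xi\pm v)=\zeta\cdot v.
\end{equation}
The limit holds because one-sided directional derivatives of $\mu$ are maxima over $\partial\mu(\xi)$.

Choose a primitive vector $\mathbf{n}\in\ZZ^d$ and $\varrho>0$ with $|\theta-\varrho\mathbf{n}|_\infty\leq\nu$. Call $h(y):=\mathbf{n}\cdot y$ the height of $y$, and put $H:=|\mathbf{n}|_\infty$. The tilted weight of a path from $x$ to $y$ is its weight times $\ee^{\theta\cdot(y-x)}$. By (\ref{killed}), the $N$-step paths from a given site which gain at most $k$ in height satisfy
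\begin{equation}\label{K}
\mbox{total tilted weight}\leq\ee^{\varrho k-\nu N}.
\end{equation}
Similarly,
\begin{equation}\label{coercive}
\delta(y)\geq\nu|y|-\varrho h(y).
\end{equation}
In particular $h(\xi)>0$, and we normalize $\xi$ so that $h(\xi)=1$. The cone $\mathbb{V}:=\{y:\nu|y|\leq4\varrho h(y)\}$ contains $\xi$ in its interior, and $\delta(y)\geq\nu|y|/2$ outside $\mathbb{V}$.

A \emph{bridge} from $x$ to $y$ is a path whose vertices, other than the last, have heights in $[h(x),h(y))$. The path with no steps is a bridge. Let $G(x,y)$ be the logarithm of the total tilted weight of the bridges from $x$ to $y$. Define $G_W(x,y)$ in the same way, using only bridges all of whose vertices $z$ satisfy $|\zeta\cdot(z-x)|\leq W$. Write $G(y):=G(0,y)$ and $G_W(y):=G_W(0,y)$.

We have $G(x,z)\geq G(x,y)+G(y,z)$, and finite terms on the right depend on disjoint layers of the environment. It follows that $\EE G(y)\leq-\delta(y)$, and that
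\[
f(y):=\EE[G(y)^-]
\]
is subadditive, with $f\geq\delta$. By Lemma \ref{conc},
\begin{equation}\label{upper}
\PP\left(G(y)\geq C-\delta(y)+s\right)\leq C\ee^{-cs^2/|y|}.
\end{equation}

If $h(y)\geq h_0:=2(d+1)H$, then there is a bridge from $0$ to $y$ with at most $C|y|$ steps which stays within distance $C$ of $[0,y]$. To construct it, begin and end with $d+1$ steps that each gain $H$, and follow a straight line in between. We call this a \emph{direct} bridge. Its tilted weight is at least $\ee^{-C|y|}$.

Suppose that $y$ is within distance $d$ of $\mathbb{V}$ and $|y|\geq C$. Use direct bridges for an initial and a final stretch of length $C|y|^{0.7}$, and Lemma \ref{rate} in between. With Lemma \ref{conc}, this gives
\begin{equation}\label{lower}
\PP\left(G_W(y)\leq-\delta(y)-C|y|^{0.7}-s\right)\leq C\ee^{-cs^2/|y|}\quad\mbox{if }W\geq|\zeta\cdot y|+C|y|^{0.7}.
\end{equation}

It is convenient to regularize $f$. Let $C_*$ be a Lipschitz constant of $\delta$, and put
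\[
F(y):=\inf_{z\in\ZZ^d}\{f(z)+C_*|y-z|\},\qquad y\in\RR^d.
\]
Then $F$ is subadditive and $C_*$-Lipschitz, $F(0)=0$, and $F\leq f$ on $\ZZ^d$. Moreover,
\begin{equation}\label{Fbounds}
F\geq\delta\mbox{ on }\RR^d,\qquad F(y)\leq\delta(y)+C|y|^{0.7}\mbox{ on }\mathbb{V}.
\end{equation}
Appending a direct bridge to a near-minimizer in the definition of $F(y)$ shows that
\begin{equation}\label{convert}
f(z)\leq C|z-y|\quad\mbox{if $z\in\ZZ^d$ and }h(z-y)\geq C(F(y)+1).
\end{equation}
Finally, let
\[
b(L):=\sup_{L'>0}F(L'\xi)\min\{1,L/L'\}^{3/4}.
\]
This function is finite and nondecreasing, and $b(kL)\leq k^{3/4}b(L)$ for $k\geq1$.

\subsection{Confinement}

\begin{lemma}\label{maximal}
For $y\in\ZZ^d$ and $t>0$, each of the three variables
\[
\sup_{0\leq h(z)\leq h(y)}\{G(z)\pm\zeta\cdot z\},\qquad\sup_{0\leq h(z)\leq h(y)}G(z,y)
\]
exceeds $t$ with probability at most $2f(y)/t$.
\end{lemma}

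\begin{proof}
Assume that $f(y)<\infty$, and put $G^+(z):=G(z)+\zeta\cdot z$. It suffices to treat a finite set of sites $z$. Let $Z$ be a lowest one with $G^+(Z)>t$, with ties broken deterministically. Let $Z:=y$ if there is none.

The environment from height $h(Z)$ upward, seen from $Z$, is independent of $(Z,G^+(Z))$ and has the original law. Repeating the construction produces a concatenation of i.i.d.\ pieces with bounded displacements. By (\ref{upper}), (\ref{freejump}) and the Borel--Cantelli lemma, the sum of the first $n$ values of $G^+$ is at most $o(n)$ almost surely. Hence $\EE G^+(Z)\leq0$. Therefore
\[
t\,\PP(\mbox{some $z$ has }G^+(z)>t)\leq\EE[G^+(y)^-]\leq f(y)+|\zeta\cdot y|\leq2f(y).
\]
The other sign is treated in the same way. For the last variable, explore downward from $y$.
\end{proof}

A path from $0$ is \emph{$W$-regular} if it stays in $\{|\zeta\cdot z|\leq W\}$, and each of its subpaths that ends no higher than it starts has at most $W$ steps.

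\begin{lemma}\label{confine}
For every $\eta>0$ there exists $C_\eta$ with the following property. If $f(y)+\log(3+|y|)\leq T$ and $W\geq C_\eta T$, then with probability at least $1-\eta$ we have $G_W(y)\geq-C_\eta T$, and the $W$-regular bridges carry at least three quarters of $\ee^{G(y)}$.
\end{lemma}

\begin{proof}
Put $t:=7T/\eta$. With probability at least $1-\eta$, we have $G(y)\geq-t$ and the three variables in Lemma \ref{maximal} are at most $t$. By (\ref{K}), bridges with more than $n:=C(|y|+t)$ steps then carry less than one eighth of the total.

Consider a bridge which is not $W$-regular. Let $s$ be the height of a vertex outside the strip, or of the initial vertex of an offending subpath. Let $z'$ be the first vertex of height at least $s$, and $z''$ the last vertex of height at most $s$. The path consists of a bridge to $z'$, a middle part which gains no height, and a bridge from $z''$ to $y$. If the middle part has $N$ steps, then $|\zeta\cdot z'|+N\geq cW$.

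By (\ref{K}), these paths, restricted to at most $n$ steps, have total tilted weight at most
\[
\sum_{z',N}\ee^{t-|\zeta\cdot z'|}\ee^{-\nu N}\ee^{t}\leq(Cn)^{d+1}\ee^{2t-cW}.
\]
This is less than $\ee^{-t}/8$ if $C_\eta$ is large.
\end{proof}

A level $s\in\ZZ$ is \emph{$R$-thin} for a path if any two of its vertices with heights within $h_0+H$ of $s$ are at most $R$ steps apart along the path.

\begin{lemma}\label{thin}
For every $\eta>0$ there exists $R$ with the following property. If $L=h(y)$ is large and $f(y)\leq L^{0.8}$, then the number of levels in $[0,L]$ which are not $R$-thin, averaged over the bridges from $0$ to $y$ and over the environment, is at most $\eta L$.
\end{lemma}

\begin{proof}
Fix a large integer $r$, and put $m:=\lceil L/r\rceil$. Cut a bridge at its first visits to $\{h\geq ir\}$, $0<i<m$. Each of the $m$ pieces gains at most $2r$ in height. Call a piece long if it has more than $8\varrho r/\nu$ steps, and short otherwise. Let $N^*$ be the total number of steps in long pieces.

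If the $i$-th piece is long and has $N_i$ steps, discard the levels within $CN_i$ of $ir$. Only short pieces come near a remaining level, and they all belong to a bounded run of consecutive short pieces. So all but $CN^*$ levels are $Cr$-thin.

Let $\tilde Z$ be the sum over bridges of the tilted weight times $\ee^{\nu N^*/4}$. By (\ref{K}), long pieces from $z$ to $z'$ contribute a factor of at most $C\ee^{-\nu|z'-z|/2}$. Short pieces contribute a factor $Y(z,z')\leq\ee^{\theta\cdot(z'-z)}g(z,z')$. This factor vanishes unless $|z'-z|\leq Cr$, and it depends only on the sites within distance $Cr$ of $z$. Thus there is a constant $q$, independent of $r$, such that the factors in each residue class of indices modulo $q$ are independent.

Put $\beta:=r^{-1/2}$. Lemma \ref{conc} gives $\EE[Y(z,z')^{q\beta}]\leq C$. Sum over the cutting points, using $(\sum a_i)^\beta\leq\sum a_i^\beta$ and H\"older's inequality across the residue classes. This yields $\EE[\tilde Z^\beta]\leq(Cr^d)^m$. Hence, with probability tending to one as $L\to\infty$,
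\[
\log\tilde Z-G(y)\leq CLr^{-1/2}\log r.
\]
By Jensen's inequality, the left side is at least $\nu/4$ times the mean of $N^*$. Now take $r$ large.
\end{proof}

The next lemma supplies a path whose subpaths can all be compared with bridges.

\begin{lemma}\label{geodesic}
Consider a sequence of pairs $(\bar y,t)$ with $|\bar y|\to\infty$, $f(\bar y)\leq t$, $\log|\bar y|=o(t)$ and $t=o(|\bar y|)$. Put $\hat y:=\bar y/|\bar y|$. There are deterministic $W,r\leq Ct$ such that, writing $z^\pm:=[z\pm r\hat y]$, the following holds with probability at least $0.99-o(1)$.

There exist a $W$-regular bridge $(z_0,\ldots,z_N)$ from $0$ to $\bar y$, with $N\leq C|\bar y|$, and numbers $\Psi_i$, with $\Psi_0=0$ and $\Psi_N=G(\bar y)$, such that
\begin{equation}\label{geo}
G_{3W}(z_i^-,z_j^+)\geq\Psi_j-\Psi_i-o(t)\quad\mbox{for all }i\leq j.
\end{equation}
Moreover, Lemma \ref{split}(b) holds for them, with $o(t)$ in place of $O(\log n)$.
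\end{lemma}

\begin{proof}
Since $\delta(\bar y)=o(|\bar y|)$, (\ref{coercive}) shows that $\hat y\in\mathbb{V}$. Take $W$ from Lemma \ref{confine}, with $\eta=0.01$. Apply Lemma \ref{split} to the $W$-regular bridges with at most $C|\bar y|$ steps. Add $\theta\cdot z_i$ to $\Psi_i$, and reset $\Psi_0$ to zero.

A subpath from $z$ to $z'$ of a $W$-regular path has heights in $[h(z)-HW,h(z')+HW]$. Choose $r=CW$ so that $rh(\hat y)\geq3HW$. We have $\delta(r\hat y)=o(t)$ and $\log|\bar y|=o(t)$. So (\ref{lower}) and a union bound show that, with probability tending to one, $G_{W/3}(z^-,z)$ and $G_{W/3}(z,z^+)$ are at least $-o(t)$ for all $|z|\leq C|\bar y|$.

These connecting bridges for $z_i$ and $z_j$, and the subpaths from $z_i$ to $z_j$, all lie in the domain that defines $G_{3W}(z_i^-,z_j^+)$. Now (\ref{geo}) follows from (\ref{supermult}) in that domain.
\end{proof}

\section{Upper tails at a corner}\label{tails}

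\begin{proposition}\label{noburst}
The following statements hold.
\begin{itemize}
\item[(a)] $F(L\xi)/\log L\to\infty$ as $L\to\infty$.
\item[(b)] For every $A\geq1$ there exists $T_0$ such that, whenever $T\geq T_0$, $T^{1.1}\leq\ell\leq L$, $b(L)\leq AT$ and $h(y)\leq\ell$,
\[
\PP\left(G_{AT}(y)+|\zeta\cdot y|\geq T\right)\leq\frac{\ell}{AL}.
\]
\end{itemize}
\end{proposition}

Both parts come from one construction.

\begin{lemma}\label{core}
There is a constant $C_1$ with the following property. Given $A\geq1$ and an integer $m\geq1$, put $J:=\lceil C_1A\rceil$. There exist $C_2\geq1$ and $T_0$, depending on $A$ and $m$, such that the following holds. Let $T\geq T_0$, $F(L\xi)+\log L\leq AT$, $h(y)\geq0$ and $u\geq0$. Put
\[
p:=\PP\left(G_{AT}(y)+|\zeta\cdot y|\geq u\right),\qquad n:=\left\lfloor\frac{L}{8J(h(y)+C_2T)}\right\rfloor.
\]
If $nmp\geq C_1J$, then $u+\log(np)\leq T/2$.
\end{lemma}

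\begin{proof}
Replacing $(\zeta,v)$ by $(-\zeta,-v)$ if necessary, assume that $\zeta\cdot y\geq0$. Put $G^+(z,z'):=G(z,z')+\zeta\cdot(z'-z)$. Since $n\geq1$, we have $L\geq T$. Choose $\bar y\in\ZZ^d$ with $f(\bar y)\leq F(L\xi)+1\leq2AT$ and $|\bar y-L\xi|\leq CL^{0.7}$. Put $W:=C_3AT$, where $C_3\geq1$ is a large constant which does not depend on $A$, $m$ or $C_1$.

\smallskip
\emph{Step 1: moving sideways.} Let $e:=[11W(R\xi+v)/(\zeta\cdot v)]$, so that $\zeta\cdot e\geq10W$. By (\ref{freejump}), we can fix $R=R(A,m)$ so that $\delta(e)-\zeta\cdot e\leq T/(32m)$ for large $T$. Then (\ref{lower}) gives
\begin{equation}\label{jump}
\PP\left(G^+(0,ie)<-T/16\right)\to0\quad\mbox{as }T\to\infty,\qquad1\leq i\leq m.
\end{equation}
Put $\Delta:=y+(m+1)e$, and choose $C_2$ so that $h(\Delta)\leq h(y)+C_2T$.

\smallskip
\emph{Step 2: candidate levels.} Put $\ell_0:=\lfloor L/(4Jn)\rfloor$. Then $\ell_0\geq h(\Delta)$ and $n\ell_0\geq L/(8J)$. For $1\leq j\leq J$, let $\mathcal{L}_j$ be the set of the $n$ integers in $[(2j-1)n\ell_0,2jn\ell_0)$ belonging to one residue class modulo $\ell_0$.

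For $\mathbf{s}\in\prod_j\mathcal{L}_j$, consider the concatenations of $J+1$ bridges which lead from $0$ to $\bar y$, stay in $\{|\zeta\cdot z|\leq W\}$, and have their junctions $z_1,\ldots,z_J$ at heights $s_1,\ldots,s_J$. Let $Z_{\mathbf{s}}$ be their total tilted weight. We claim that the residue classes can be chosen so that
\begin{equation}\label{goodcuts}
\PP(Z_{\mathbf{s}}\geq\ee^{-W})\geq0.99\quad\mbox{on average over }\mathbf{s}.
\end{equation}

Choose the classes and $\mathbf{s}$ uniformly at random. Each $s_j$ is then uniform on an interval of length at least $L/(8J)$. By Lemmas \ref{confine} and \ref{thin}, there is $R'=R'(J)$ such that the following holds with probability at least $0.99$: we have $G(\bar y)\geq-W/2$, and half of the weight is carried by $(W/2)$-regular bridges for which every $s_j$ is $R'$-thin.

For such a bridge and each $j$, take the first and the last vertex with height within $h_0+H$ of $s_j$. Replace the part between them by two direct bridges which meet at a nearby site of height $s_j$. The multiplicity of this map, the change in weight and the displacement of the path are bounded in terms of $J$ and $R'$. For large $T$, (\ref{goodcuts}) follows. Fix suitable classes.

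\smallskip
\emph{Step 3: inserting favorable pieces.} For each $\mathbf{s}$, define a new environment by
\[
w^{\mathbf{s}}(z,\cdot):=w(z+j\Delta,\cdot)\quad\mbox{if }s_j\leq h(z)<s_{j+1},\qquad0\leq j\leq J,
\]
where $s_0:=-\infty$ and $s_{J+1}:=\infty$. It has the same law as $w$. From now on, evaluate $Z_{\mathbf{s}}$ in $w^{\mathbf{s}}$. Call $\mathbf{s}$ good if $Z_{\mathbf{s}}\geq\ee^{-W}$, and in that case let $Q_{\mathbf{s}}$ be the law of the junctions $\mathbf{z}$ under the normalized weights. All these objects are measurable with respect to the $\sigma$-algebra $\mathcal{M}$ generated by $w$ in the disjoint strips
\[
\Sigma_j:=\{z:|\zeta\cdot(z-j\Delta)|\leq W\},\qquad0\leq j\leq J.
\]

A path counted in $Z_{\mathbf{s}}$ consists of $J+1$ bridges in the original environment, one in each strip. The $j$-th gap between them leads from $z_j+(j-1)\Delta$ to $z_j+j\Delta$. Given $\mathbf{i}\in\{1,\ldots,m\}^J$, we fill this gap with three bridges, whose displacements are
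\[
i_je,\qquad y,\qquad(m+1-i_j)e.
\]
The first and third are called jumps. The second starts at $x_j:=z_j+(j-1)\Delta+i_je$. Let
\[
E_j:=\{G_{AT}(x_j,x_j+y)+\zeta\cdot y\geq u\},
\]
an event of probability $p$.

Whatever $\mathbf{z}$ is, $E_j$ depends only on the sites $z$ satisfying
\[
0\leq h(z)-s_j-h((j-1)\Delta+i_je)<h(y),\qquad|\zeta\cdot(z-(j-1)\Delta-i_je)|\leq2W.
\]
These regions are disjoint from the strips. They are also pairwise disjoint for distinct triples $(j,s_j,i_j)$.

\smallskip
\emph{Step 4: counting.} Define
\[
N:=\sum_{\mathbf{s}\ \mathrm{good}}\ \sum_{\mathbf{i}}\sum_{\mathbf{z}}Q_{\mathbf{s}}(\mathbf{z})\prod_{j=1}^J\mathbf{1}_{E_j},\qquad q:=(nmp)^J.
\]
By (\ref{goodcuts}), at least half of the $\mathbf{s}$ are good with probability at least $0.98$. In that case $\EE[N\,|\,\mathcal{M}]\geq q/2$. If two terms share exactly $k$ of the pairs $(s_j,i_j)$, then their products of indicators have conditional covariance at most $p^{2J-k}-p^{2J}$. Therefore,
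\[
\mathrm{Var}(N\,|\,\mathcal{M})\leq q^2\left(\left(1+\frac1{nmp}\right)^J-1\right)\leq q^2(\ee^{1/C_1}-1).
\]
If $C_1$ is large, then $N\geq q/4$ with probability at least $0.9$.

Let $N'$ be the part of $N$ in which one of the $2J$ jumps has $G^+<-T/16$. For fixed $(\mathbf{s},\mathbf{i},\mathbf{z})$, the jumps occupy layers used neither by $w^{\mathbf{s}}$ nor by $E_1,\ldots,E_J$. So (\ref{jump}) gives $\EE N'=o(q)$. For large $T$, we conclude that $N-N'\geq q/8$ with probability at least $0.8$.

Each path that we have built is a bridge from $0$ to $\bar y+J\Delta$, and it determines $\mathbf{s}$. Indeed, suppose that $\mathbf{s}$ and $\mathbf{s}'$ first differ at $j$, with $s_j<s_j'$. The first vertex of height at least $s_j+jh(\Delta)$ lies in $\Sigma_j$ under $\mathbf{s}$, and in $\Sigma_{j-1}$ under $\mathbf{s}'$. Given $\mathbf{s}$ and $\mathbf{i}$, the path determines its pieces. Thus each path is counted at most $m^J$ times. Since $|\zeta\cdot\bar y|\leq2AT$, with probability at least $0.8$,
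\[
G^+(0,\bar y+J\Delta)\geq J(u+\log(np))-JT/8-W-2AT-\log8.
\]

On the other hand, $h(\bar y+J\Delta)\leq h(2\bar y)$ and $f(2\bar y)\leq4AT$. By Lemma \ref{maximal}, the left side is at most $40AT$ with probability at least $0.8$. Hence
\[
u+\log(np)\leq T/8+(C_3+45)AT/J,
\]
which is at most $T/2$ if $C_1$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{noburst}]
Suppose that $F(L\xi)\leq(A-1)\log L$ for arbitrarily large $L$. Apply Lemma \ref{core} with $T=\log L$, $y=0$, $u=0$ and $m=1$. Then $p=1$ and $\log n=(1-o(1))T$, a contradiction. This proves (a).

For (b), use Lemma \ref{core} with $KL$ in place of $L$ and $2K^{3/4}A$ in place of $A$. This is allowed by (a). The resulting $J$ is at most $CAK^{3/4}$, so we can fix $K=K(A)$ with $K\geq32J$. Take $m:=\lceil C_1JA\rceil$ and $u:=T$.

For large $T$ we have $C_2T\leq\ell$, and hence $n\geq L/\ell$. If (b) failed, then $np\geq1/A$ and $nmp\geq C_1J$. The lemma would give $T-\log A\leq T/2$, which is false for large $T$.
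\end{proof}

\section{Differentiability of the Lyapunov norm}\label{diffsection}

We now derive a contradiction under each of the two hypotheses of Theorem \ref{norm}.

\subsection{The planar case}

\begin{proof}[Proof of Theorem \ref{norm} when $d=2$]
Let $\ell$ maximize $F(\ell\xi)\min\{1,L_0/\ell\}^{3/4}$, and put $t:=F(\ell\xi)$. Then
\begin{equation}\label{contact}
F(L\xi)\leq b(L)\leq t\max\{1,L/\ell\}^{3/4}\quad\mbox{for all }L>0.
\end{equation}
Let $L_0\to\infty$. By Proposition \ref{noburst}(a), we have $\ell\to\infty$ and $\log\ell=o(t)$. Also, $t\leq C\ell^{0.7}$. By Proposition \ref{noburst}(b), for all fixed $A,\epsilon>0$,
\begin{equation}\label{planarno}
\sup_{h(y)\leq2\ell}\PP\left(G_{At}(y)+|\zeta\cdot y|\geq\epsilon t\right)\to0.
\end{equation}
We will show that $f([\ell\xi])=o(t)$. This contradicts $t=F(\ell\xi)\leq f([\ell\xi])+C$.

Fix a large integer $K$. Choose $\bar y$ with $f(\bar y)\leq2K^{3/4}t$ and $|\bar y-K\ell\xi|\leq CK^{3/4}t$. Take the path of Lemma \ref{geodesic}, for which $W,r\leq CK^{3/4}t$. Put $\ell':=\ell-2rh(\hat y)-C_4$, where $C_4$ is a large constant. For $0\leq k<K$, let $z_{(k)}$ be the first vertex of height at least $k\ell'$, and let $z_{(K)}:=\bar y$. Write $\Psi_{(k)}$ for the corresponding values of $\Psi$.

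In the plane, $h(z)$ and $\zeta\cdot z$ are linear coordinates. The height of $z_{(k)}^\pm$ is deterministic up to a constant, and its other coordinate is $O(W)$. So $z^\pm_{(k)}$ can be joined, by a direct bridge of length at most $ct/K$, to one of a set of deterministic sites whose size is bounded in terms of $K$. Apply (\ref{planarno}) to all pairs of these sites, and use (\ref{geo}). With probability at least $1/2$, for large $\ell$, the path exists, $G(\bar y)\geq-8K^{3/4}t$, and
\[
a_k:=t/K-(\Psi_{(k+1)}-\Psi_{(k)})\geq|\zeta\cdot(z_{(k+1)}-z_{(k)})|\quad\mbox{for all }k<K.
\]

The $a_k$ are nonnegative, and their sum is at most $9K^{3/4}t$. Put $m:=\lfloor K^{1/8}\rfloor$. Some run of $2m$ consecutive indices below $K-1$ therefore has $\sum a_k\leq\epsilon t$, where $\epsilon:=CK^{-1/8}$. Along this run, the numbers $\zeta\cdot z_{(k)}$ lie within $2\epsilon t$ of a single multiple $c_0$ of $\epsilon t$, with $|c_0|\leq CW$.

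Let $x_k$ be a lattice point nearest to the point with coordinates $h=k\ell'-rh(\hat y)-C_4/2$ and $\zeta\cdot x=c_0$. By (\ref{geo}) and two direct bridges,
\[
G(x_k,x_k+[\ell\xi])\geq-C\epsilon t\quad\mbox{for every $k$ in the run}.
\]
For a fixed run and a fixed $c_0$, every second one of these events can be used to form an independent family. There are at most $CK^2$ choices of the run and of $c_0$. Hence
\[
CK^2\,\PP\left(G([\ell\xi])\geq-CK^{-1/8}t\right)^m\geq1/2.
\]
Since $K$ is arbitrary, $G([\ell\xi])^-/t\to0$ in probability.

It remains to check uniform integrability. Apply (\ref{contact}) at $L=\ell-Ct$. This gives $y'$ with $f(y')\leq2t$, $|y'-\ell\xi|\leq Ct$ and $h(y')\leq h([\ell\xi])-2h_0$. By Lemma \ref{confine}, $\PP(G_{Ct}(y')\geq-Ct)\geq1/2$. Place $k$ translates of this event in disjoint adjacent strips, each starting at height $h_0$. They are independent, and each can be joined to $0$ and to $[\ell\xi]$ by direct bridges of length at most $Ckt$. Thus $\PP(G([\ell\xi])<-Ckt)\leq2^{-k}$ for all $k\geq1$.
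\end{proof}

\subsection{A Gaussian lemma}

When $d\geq3$, a corner need not confine paths in all transversal directions. We use smoothness to convert the bound on the upper tail into concentration.

\begin{lemma}\label{gauss}
Let $Y$ be a standard Gaussian vector in $\RR^N$. Let $\Phi$ be bounded, and suppose that $\Phi+C_0|\cdot|_2^2$ is convex. For every $\epsilon\in(0,1)$ there exists $K_\epsilon$, depending only on $\epsilon$ and $C_0$, such that the following holds. If $S\geq1$, $T\geq K_\epsilon S$ and $\PP(\Phi(Y)\geq\epsilon T)<\ee^{-K_\epsilon S}$, then
\[
\PP\left(\Phi(Y)\geq4\epsilon T-\min\{\EE[\Phi(Y)^-],T\}\right)\leq\ee^{-S}.
\]
\end{lemma}

\begin{proof}
We use two facts about a Brownian motion $B$ in $\RR^N$; see \cite[Section 2]{Lehec}.
\begin{itemize}
\item If $u$ is adapted, then the law of $B_1+\int_0^1u$ has relative entropy at most $\frac12\EE\int_0^1|u|_2^2$ with respect to the law of $Y$.
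\item If $\PP(Y\in E)>0$, then F\"ollmer's drift $u$ gives $B_1+\int_0^1u$ the law of $Y$ conditioned on $E$, and $\frac12\EE\int_0^1|u|_2^2=-\log\PP(Y\in E)$.
\end{itemize}
F\"ollmer's drift is a smooth function of time and position before time $1$. So pathwise uniqueness holds, and the drift can be realized on any given $B$.

Put $a:=4\epsilon T-\min\{\EE[\Phi(Y)^-],T\}$, and suppose that $\PP(\Phi(Y)\geq a)>\ee^{-S}$. Then $-T\leq a<\epsilon T$. We claim that
\begin{equation}\label{lowertail}
\PP(\Phi(Y)\leq a-j\epsilon T)\leq\ee^{-jS}\quad\mbox{for all integers }j\geq1.
\end{equation}

Suppose that this fails for some $j$. Let $u_1$ and $u_2$ be the drifts for $\{\Phi\geq a\}$ and $\{\Phi\leq a-j\epsilon T\}$, realized on the same $B$. Let $Y_1$ and $Y_2$ be the resulting endpoints. Put $k:=3/(j\epsilon)$ and $Y_3:=(1+k)Y_1-kY_2$. Then $Y_3$ is the endpoint for the drift $(1+k)u_1-ku_2$. Its law therefore has relative entropy at most
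\[
2(1+k)^2S+2k^2jS\leq50S/\epsilon^2.
\]
By semiconvexity,
\[
\Phi(Y_3)\geq(1+k)\Phi(Y_1)-k\Phi(Y_2)-C_0k(1+k)|Y_1-Y_2|_2^2.
\]
Since $\EE|Y_1-Y_2|_2^2\leq4(1+j)S$, with probability at least $1/2$ we have
\[
\Phi(Y_3)\geq a+3T-192C_0S/\epsilon^2\geq T,
\]
provided that $K_\epsilon$ is large. The entropy inequality then gives $\PP(\Phi(Y)\geq T)\geq\exp\{-102S/\epsilon^2\}$. This contradicts the hypothesis, and proves (\ref{lowertail}).

By (\ref{lowertail}), $\EE[\Phi(Y)^-]\leq a^-+2\epsilon T\leq3\epsilon T-a$. This contradicts the definition of $a$.
\end{proof}

Suppose that $w$ is smooth and $D$ is finite, and regard $\log g_D(x,y)$ as a function of the underlying Gaussian vectors. Its Hessian is the sum of a covariance matrix and a block-diagonal matrix. The block at a site is a combination of the Hessians of the coordinates of $\varphi$, whose coefficients are the mean numbers of steps from that site in each direction. These are bounded by Lemma \ref{conc}. So Lemma \ref{gauss} applies, with $C_0$ independent of $D$, $x$ and $y$.

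A finite $G_W(y)$ is an increasing uniform limit of such functions, up to an additive constant. Hence the lemma also applies to $G_W(y)$, with $5\epsilon$ in place of $4\epsilon$.

\subsection{Choice of scale}

Let $\mathcal{B}$ be the set of $y\in\mathbb{V}$ with $|y|\geq1$ such that
\begin{equation}\label{bpoint}
F(ky)\leq k^{3/4}F(y)\quad\mbox{for some }k\in[2,4].
\end{equation}
By (\ref{Fbounds}), every $y\in\mathcal{B}$ has $\delta(y)\leq C|y|^{0.7}$, and hence $F(y)\leq C|y|^{0.7}$. So
\[
\tau(\ell):=\sup_{y\in\mathcal{B}}F(y)\min\{1,\ell/|y|\}^{3/4}
\]
is finite and nondecreasing. It satisfies $\tau(k\ell)\leq k^{3/4}\tau(\ell)$ for $k\geq1$, and is therefore continuous.

Take $y\in\mathbb{V}$ with $|y|\geq1$, and $k\geq2$. Move from $y$ to $ky$ by factors in $[2,4]$, and stop at the first point of $\mathcal{B}$, if there is one. This gives
\begin{equation}\label{ray0}
F(y)\leq\max\{k^{-3/4}F(ky),\ \tau(|y|)\}.
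\end{equation}
Letting $k\to\infty$ with $y=L\xi$ shows that $b(L)\leq C\tau(L)$ for large $L$. In particular, $\tau(L)/\log L\to\infty$. We also obtain
\begin{equation}\label{ray}
F(sy)\leq C\left(s^{3/4}F(y)+\tau(s|y|)+1\right)\quad\mbox{for all $y\in\RR^d$ and }s\in(0,1].
\end{equation}
For $y\in\mathbb{V}$, this follows from (\ref{ray0}) and $F(sy)\leq2F(sy/2)$. For $y\notin\mathbb{V}$, use $F(sy)\leq C_*s|y|\leq Cs\delta(y)$.

\begin{lemma}\label{scale}
Given $\epsilon\in(0,1)$ and $M\geq1$, there exist $A$ and a sequence of pairs $(y,\sigma)\in\mathcal{B}\times(0,\epsilon^2]$ with $\ell:=|y|\to\infty$ such that $t:=F(y)$ satisfies
\[
\tau(\ell)\leq2t,\qquad\tau(\sigma\ell)\leq\epsilon^2t,\qquad\tau(\sigma^{-M}\ell)\leq At.
\]
\end{lemma}

\begin{proof}
For large $j$, let $\ee^{k_j}$ be the first point at which $\tau=2^j$. Then $k_{j+1}-k_j\geq\log2$. Choose integers $m$ and $J$ with $2^{-m}\leq\epsilon^2/2$ and $J>Mm$. We claim that
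\[
k_{j+J}-k_j\geq M(k_j-k_{j-m})\quad\mbox{for infinitely many }j.
\]
Indeed, summed over $j\leq n$, the left side is at least $Jk_n-O(1)$, while the right side is at most $Mmk_n+O(1)$.

For such a $j$, put $\ell_0:=\ee^{k_j}$ and $\sigma:=\ee^{k_{j-m}-k_j}$. Choose $y\in\mathcal{B}$ with $F(y)\min\{1,\ell_0/|y|\}^{3/4}\geq\tau(\ell_0)/2$. For every $s>0$,
\[
\tau(s\ell)\leq\max\{1,\ell/\ell_0\}^{3/4}\tau(s\ell_0)\leq2t\,\tau(s\ell_0)/\tau(\ell_0).
\]
Take $s=1$, $\sigma$ and $\sigma^{-M}$, and put $A:=2^{J+1}$. Finally, $t\geq2^{j-1}$ forces $\ell\to\infty$.
\end{proof}

\subsection{The smooth case}

\begin{proof}[Proof of Theorem \ref{norm} when $w$ is smooth]
We will choose a large constant $C_5$, then a small $\epsilon$, and then a large $M$. Constants denoted by $C$ do not depend on these choices. We work along the sequence given by Lemma \ref{scale}, on which $\log\ell=o(t)$ and $t\leq C\ell^{0.7}$.

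Take $k$ as in (\ref{bpoint}), and choose $\bar y\in\ZZ^d$ with
\begin{equation}\label{ybar}
f(\bar y)+C_*|ky-\bar y|\leq k^{3/4}t+1\leq3t.
\end{equation}
By Markov's inequality, $G(\bar y)\geq-1.1f(\bar y)$ with probability at least $1/11$. Thus, with probability at least $0.08-o(1)$, the path of Lemma \ref{geodesic} exists and
\begin{equation}\label{PsiN}
\Psi_N\geq-1.1f(\bar y)\geq-4t.
\end{equation}
We will confine this path to smaller and smaller convex sets, and then split it to improve the bound on $F(y)$.

\smallskip
\emph{Step 1: the convex sets.} Let $T$ range over $C_5t,2C_5t,4C_5t,\ldots$, up to the first value exceeding $\ell^{0.8}$. Define
\[
\mathcal{S}_T:=\mathrm{conv}\{z\in\RR^d:F(\bar y+z)\leq T,\ F(2\bar y-z)\leq T\}.
\]
This set is compact and symmetric about $\bar y/2$. By (\ref{coercive}), it lies within distance $C\ell$ of the origin. Put $\mathcal{K}_T:=\mathcal{S}_T+\bar y$. By Carath\'eodory's theorem, subadditivity, (\ref{ray}) and Lemma \ref{scale},
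\begin{equation}\label{cheap}
F\leq C\epsilon T\quad\mbox{on }\sigma\mathcal{K}_T.
\end{equation}

With probability $1-o(1)$, (\ref{upper}) gives $G(z,z')\leq-\delta(z'-z)+\ell^{0.6}$ for all $|z|,|z'|\leq C\ell$. By (\ref{geo}) and (\ref{PsiN}), the path then satisfies $\delta(z_i)+\delta(\bar y-z_i)\leq C\ell^{0.7}$ for all $i$. So $\bar y+z_i$ and $2\bar y-z_i$ belong to $\mathbb{V}$, by (\ref{coercive}). By (\ref{Fbounds}), the path lies in $\mathcal{S}_T$ for the largest value of $T$.

\smallskip
\emph{Step 2: a uniform bound for bridges.} We show that there are numbers $\rho_T\in[0,7\epsilon^2]$ such that, with probability at least $0.99$,
\begin{equation}\label{uniform}
G_{3W}(z^-,z'^+)\leq-\min\{F(z'-z+\rho_T\bar y),T\}+C\epsilon T
\end{equation}
for all $T$ and all sites $z,z'\in\mathcal{S}_T$.

By the usual volume argument, $\mathcal{S}_T$ is covered by at most $(3/\sigma)^d$ cells of the form $a+\sigma(\mathcal{S}_T-\bar y/2)$, with $a\in\mathcal{S}_T$. If $z$ lies in the cell centered at $a$, then symmetry gives
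\begin{equation}\label{cell}
\pm(z-a)+\tfrac32\sigma\bar y\in\sigma\mathcal{K}_T.
\end{equation}
Fix two cells, centered at $a$ and $a'$. Put $r_T:=r+C_6\epsilon T$, where $C_6$ is a large constant, and let
\[
x:=[a-\tfrac32\sigma\bar y-r_T\hat y],\qquad x':=[a'+\tfrac32\sigma\bar y+r_T\hat y].
\]
Let $z$ and $z'$ be sites in the respective cells. By (\ref{cheap}), (\ref{cell}) and (\ref{convert}), both $f(z^--x)$ and $f(x'-z'^+)$ are at most $C\epsilon T$. By Lemma \ref{confine}, each of
\begin{equation}\label{ends}
G_{C\epsilon T}(x,z^-)\geq-C\epsilon T,\qquad G_{C\epsilon T}(z'^+,x')\geq-C\epsilon T
\end{equation}
has probability at least $1/2$.

Put $\Phi:=G_{CT}(x,x')$. We next remove the dependence on $z$ and $z'$ at the cost of a constant factor. Given $u\in\RR$, let $E:=\{\Phi\geq u-C\epsilon T\}$. Let $\mathcal{F}_{[s,s')}$ be generated by the weights with heights in $[s,s')$. Suppose that $G_{3W}(z^-,z'^+)\geq u$ for some $z,z'$ in the two cells. The events in (\ref{ends}) are independent of each other and of the intervening layer. So $\PP(E\,|\,\mathcal{F}_{[s,s')})\geq1/4$ for $s=h(z^-)$ and $s'=h(z'^+)$.

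By independence, conditioning on $\mathcal{F}_{[s,s')}$ amounts to conditioning first on $\mathcal{F}_{[s,\infty)}$ and then on $\mathcal{F}_{(-\infty,s')}$. Two applications of Doob's $L^2$ inequality (Cairoli's argument) give
\[
\Big\|\sup_{s\leq s'}\PP(E\,|\,\mathcal{F}_{[s,s')})\Big\|_2\leq4\,\PP(E)^{1/2}.
\]
Consequently,
\begin{equation}\label{cairoli}
\PP\Big(\max_{z,z'}G_{3W}(z^-,z'^+)\geq u\Big)\leq256\,\PP(\Phi\geq u-C\epsilon T).
\end{equation}

We have $h(x'-x)\leq C\ell$. Put $L:=C\ell\sigma^{-M}T/t$. Lemma \ref{scale} gives $b(L)\leq C\tau(L)\leq CAT$. Apply Proposition \ref{noburst}(b) with $\epsilon T$ in place of $T$, $C\ell$ in place of $\ell$, and $CA/\epsilon$ in place of $A$. For large $\ell$, we get
\[
\PP(\Phi\geq\epsilon T)<\sigma^Mt/T.
\]
Define $S$ by $\ee^{-K_\epsilon S}=\sigma^Mt/T$. Then $S\geq1$ if $M$ is large. Also, $K_\epsilon S\leq\log L=o(T)$ by Proposition \ref{noburst}(a). Since $\EE[\Phi^-]\geq F(x'-x)$, Lemma \ref{gauss} yields
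\begin{equation}\label{pinned}
\PP\left(\Phi\geq5\epsilon T-\min\{F(x'-x),T\}\right)\leq(\sigma^Mt/T)^{1/K_\epsilon}.
\end{equation}
This is trivial if $\Phi=-\infty$.

Put $\rho_T:=6\sigma+2r_T/|\bar y|$, which is at most $7\epsilon^2$ for large $\ell$. Then
\[
z'-z+\rho_T\bar y=(x'-x)+(z'-a'+\tfrac32\sigma\bar y)+(a-z+\tfrac32\sigma\bar y)+O(1).
\]
So $F(z'-z+\rho_T\bar y)\leq F(x'-x)+C\epsilon T$, by (\ref{cheap}) and (\ref{cell}). Combine this with (\ref{cairoli}) and (\ref{pinned}). The probability that (\ref{uniform}) fails is at most
\[
256(3/\sigma)^{2d}\sum_T(\sigma^Mt/T)^{1/K_\epsilon}.
\]
The sum is geometric and $\sigma\leq\epsilon^2$. So this is less than $0.01$ once $M$ is large in terms of $\epsilon$.

\smallskip
\emph{Step 3: shrinking the sets.} For large $\ell$, all of the above events hold simultaneously with positive probability. Fix such an environment, and suppose that the path lies in $\mathcal{S}_T$.

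By (\ref{geo}) and (\ref{uniform}), $\Psi_j-\Psi_i\leq C\epsilon T$ for all $i\leq j$. Apply this to the pairs $(0,i)$ and $(j,N)$, and use (\ref{PsiN}). It follows that $\Psi_j-\Psi_i\geq-4t-C\epsilon T$. If $C_5$ is large and $\epsilon$ is small, the minimum in (\ref{uniform}) therefore cannot equal $T$ for $(z,z')=(z_i,z_j)$. Hence
\begin{equation}\label{pieces}
F(z_j-z_i+\rho_T\bar y)\leq\Psi_i-\Psi_j+C\epsilon T\leq4t+C\epsilon T\quad\mbox{for all }i\leq j.
\end{equation}

By (\ref{ray}), $F((1-\rho_T)\bar y)\leq Ct$. Taking first $i=0$ and then $j=N$ in (\ref{pieces}), we find that every vertex $z$ of the path satisfies
\[
\max\{F(\bar y+z),F(2\bar y-z)\}\leq Ct+C\epsilon T\leq T/2.
\]
This last inequality fixes $C_5$. So the path lies in $\mathcal{S}_{T/2}$. By downward induction, (\ref{pieces}) holds for $T=C_5t$.

\smallskip
\emph{Step 4: splitting.} Take $T=C_5t$ and $\alpha:=1/k-(d+2)\rho_T\in[0,1]$. The $d+2$ pairs provided by Lemma \ref{geodesic} satisfy
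\[
\sum(z_j-z_i+\rho_T\bar y)=\bar y/k+O(1).
\]
By subadditivity, (\ref{pieces}) and (\ref{PsiN}),
\[
F(\bar y/k)\leq-\alpha\Psi_N+CC_5\epsilon t\leq1.1f(\bar y)/k+CC_5\epsilon t.
\]
Now use (\ref{ybar}) and $1.1\cdot2^{-1/4}<0.93$:
\[
t=F(y)\leq F(\bar y/k)+C_*|y-\bar y/k|\leq0.93t+1+CC_5\epsilon t.
\]
This is impossible if $\epsilon$ is small and $t$ is large.
\end{proof}

\section{Rate function}\label{ratesection}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\theta_*$ attain the minimum in (\ref{lambdastar}). For $\lambda>\lambda_*$, the weights
\[
w_\lambda(x,z):=\pi(x,x+z)\ee^{\theta_*\cdot z-\lambda}
\]
satisfy (\ref{killed}), and they are smooth if $\pi$ is. Let $g_\lambda$ and $\mu_\lambda$ be the corresponding Green function and norm. Put $a_\lambda(y):=\mu_\lambda(y)+\theta_*\cdot y$. By Theorem \ref{norm}, $a_\lambda$ is differentiable away from the origin.

We first identify $a_\lambda$. For every $\theta$,
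\[
\sum_{n\geq0}\ee^{-\lambda n}E_o^\omega[\ee^{\theta\cdot X_n}]=\sum_{y\in\ZZ^d}g_\lambda(0,y)\ee^{(\theta-\theta_*)\cdot y}.
\]
The left side converges if $\Lambda_q(\theta)<\lambda$, and diverges if $\Lambda_q(\theta)>\lambda$. By Lemma \ref{conc}, $\log g_\lambda(0,y)=-\mu_\lambda(y)+o(|y|)$ almost surely. So the right side converges in the interior of the convex body $\{\theta:\theta\cdot y\leq a_\lambda(y)\mbox{ for all }y\}$, and diverges outside that body. Taking closures shows that $a_\lambda$ is the support function of $\{\Lambda_q\leq\lambda\}$.

Next, consider the dependence on $\lambda$. Under the normalized weights on paths from $0$ to $y$, the mean and the variance of the length equal $-\partial_\lambda\log g_\lambda(0,y)$ and $\partial_\lambda^2\log g_\lambda(0,y)$, respectively. Condition on the chronological loop erasure $(x_0,\ldots,x_N)$, where $N\geq|y|$. The erased loops are then independent, and the loop at $x_i$ is constrained only to avoid $x_0,\ldots,x_{i-1}$.

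For $i<N$, both the empty loop and the loop $(x_i,x_{i+1},x_i)$ have probability bounded below, locally uniformly in $\lambda>\lambda_*$. So the variance is at least $c|y|$, and
\begin{equation}\label{strict}
\lambda\mapsto a_\lambda(\xi)\mbox{ is strictly concave for every }\xi\neq0.
\end{equation}
Moreover, the probability of a non-empty loop is bounded below uniformly on $(\lambda_*,\lambda_*+1]$. So the mean length is at least $(1+c)|y|$ there, and
\begin{equation}\label{slope}
a_{\lambda_*+1}(\xi)-a_\lambda(\xi)\geq(1+c)|\xi|(\lambda_*+1-\lambda)\quad\mbox{for }\lambda\in(\lambda_*,\lambda_*+1].
\end{equation}

Suppose that $\Lambda_q$ is affine on a non-degenerate segment in $\mathcal{C}$. A subgradient $\xi$ at the midpoint is nonzero, and it is a subgradient along the whole segment. Each $\theta$ in the segment therefore maximizes $\theta'\mapsto\theta'\cdot\xi$ over $\{\Lambda_q\leq\lambda\}$, where $\lambda=\Lambda_q(\theta)$. In other words,
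\[
\theta\in\partial a_\lambda(\xi)\quad\mbox{and}\quad a_\lambda(\xi)=\lambda+I_q(\xi).
\]
If $\lambda$ is constant along the segment, the first relation contradicts the differentiability of $a_\lambda$. Otherwise, the second contradicts (\ref{strict}). This proves the assertion about $\Lambda_q$.

Let $|\xi|<1$. The set $\partial I_q(\xi)$ is non-empty and convex, and $\Lambda_q$ is affine on it. If it meets the open set $\mathcal{C}$, it is therefore a single point. The complement of $\mathcal{C}$ is $\partial I_q(0)$, and $I_q$ is affine on $[0,\xi]$ if and only if $\partial I_q(\xi)$ meets $\partial I_q(0)$. Thus
\[
\xi\in\mathcal{A}\iff\partial I_q(\xi)\mbox{ meets }\mathcal{C},
\]
and $I_q$ is differentiable on $\mathcal{A}$. Since $I_q$ is convex, its gradient is continuous there.

If $\xi\notin\mathcal{A}$, take $\theta\in\partial I_q(\xi)$ with $\Lambda_q(\theta)=\lambda_*$. For every $\lambda>\lambda_*$,
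\[
\lambda_*+I_q(\xi)=\theta\cdot\xi\leq a_\lambda(\xi)\leq\lambda+I_q(\xi).
\]
Letting $\lambda\downarrow\lambda_*$ in (\ref{slope}) gives $(1+c)|\xi|\leq1$. This proves part (a).

If the walk is non-nestling, then $\lambda_*<0$ by (\ref{lambdastar}), so $0\in\mathcal{C}$. Also, $|\xi_o|<1$ by ellipticity, and $I_q(\xi_o)=0$. Hence $0\in\partial I_q(\xi_o)$, which proves part (b).
\end{proof}

\end{document}
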